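\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Convergent and divergent normal forms at CR singularities with a maximal complex tangent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A real analytic $2p$-submanifold of $(\C^{2p},0)$ with a maximal complex tangent and the maximal number of deck transformations defines a reversible biholomorphism $\sigma$. Gong and Stolovitch asked whether, for $p\geq2$ and prescribed non-resonant eigenvalues, the submanifold can be chosen so that every Poincar\'e--Dulac normal form of $\sigma$ diverges. We prove that this is possible for every spectrum that occurs at all, and that the submanifold can be taken real algebraic. We also determine the generic behaviour. All normal forms diverge generically, except when $p=2$ and no eigenvalue has modulus one. In that case a generic $\sigma$ has a convergent normal form, although no normalizing transformation converges. This is proved by normalizing $\sigma$ modulo monomial ideals.

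In the last part we show that almost every polynomial Hamiltonian of given degree at least $3$, with a given non-resonant quadratic part, has a divergent Birkhoff normal form, outside the classical cases of convergence.
\end{abstract}

\tableofcontents

\section{Introduction}

This article deals with the normal forms of real analytic submanifolds at a CR singularity. A formal normal form raises two problems of convergence. One may ask whether some transformation leading to it converges, or whether the normal form itself does. We shall mostly be concerned with the second problem. The normal forms in question are not unique, so a divergence statement has to cover all of them at once.

The subject goes back to E.~Bishop \cite{bishop}, who wrote a surface of $\C^2$ with a nondegenerate complex tangent as a perturbation of a quadric $z_2=z_1\bar z_1+\gamma(z_1^2+\bar z_1^2)$. For $\gamma\neq0$, J.~Moser and S.~Webster \cite{MW} attached to the surface two holomorphic involutions and studied their product $\sigma$. When the eigenvalues of $\sigma$ are not roots of unity, they found an algebraic normal form. The transformation converges in the elliptic case and may diverge in the hyperbolic one; see \cite{gong94,chen} for the role of arithmetic conditions there. In both cases $\sigma$ has a convergent normal form.

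X.~Gong and L.~Stolovitch \cite{GS1,GS2} extended this theory to $2p$-dimensional submanifolds of $\C^{2p}$ whose tangent space at the origin is complex, and whose complexification has the maximal number $2^p$ of deck transformations. In suitable coordinates, these are the submanifolds
\begin{equation}\label{M}
M:\qquad z_{p+j}=R_j(z',\bar z')^2,\quad j=1,\dots,p,
\end{equation}
where $z'=(z_1,\dots,z_p)$, the map $R(z',w')$ is holomorphic, $R(0)=0$ and $\partial R/\partial w'(0)$ is invertible. Again there is a product of two involutions $\sigma$. Its eigenvalues $\mu_1^{\pm1},\dots,\mu_p^{\pm1}$ are called {\bf non-resonant} if $\mu^k\neq1$ for all nonzero $k\in\Z^p$. In \cite{GS2} they constructed an example with $p=3$, and with specially chosen eigenvalues, for which all Poincar\'e--Dulac normal forms of $\sigma$ diverge. Their recent survey \cite[Problem 11.2]{GS3} asks whether such a submanifold exists for any $p>1$ and prescribed non-resonant eigenvalues.

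We shall solve this problem. A non-resonant spectrum comes from some submanifold (\ref{M}) exactly when it is stable under complex conjugation and contains no negative number. We show that, {\it for $p\geq2$, every such spectrum comes from a real algebraic submanifold for which all normal forms of $\sigma$ diverge} (Theorem \ref{main}). No arithmetic condition is involved.

We shall also determine what happens for a generic submanifold, and here the answer is not uniform. If $p\geq3$, or if $p=2$ and some eigenvalue has modulus one, divergence of all normal forms is generic (Theorem \ref{generic}). If $p=2$ and no eigenvalue has modulus one, a condition on the $3$-jet of $\sigma$ guarantees a convergent normal form, although generically no normalizing transformation converges (Theorem \ref{convergent}). In this last case, the examples of Theorem \ref{main} have to be degenerate.

The idea behind these results comes from Stolovitch's article \cite{St}. There, the conjugacy equation is solved only modulo a monomial ideal. Only the divisors attached to monomials outside the ideal then intervene, and the majorant method can give the convergence of this part of the transformation even when the whole of it diverges. In \cite{St} the aim is to find invariant analytic sets on which the map is linear. We shall use the idea for another purpose. For a generic $\sigma$, the formal invariants are $p$ hypersurfaces in the space of frequencies; this is a geometric form of the formal classification of \cite{GS2}. The $j$th hypersurface only depends on the normalization modulo an ideal $(\xi_j,\eta_j)^2$, so its convergence is decided by the divisors outside this ideal. Our normal form is not linear modulo the ideal, and we handle this as in the majorant arguments of \cite{moser56,MW}.

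For divergence we combine two older ideas. The first is Poincar\'e's observation that resonances create poles in perturbation series \cite{poincare}; such poles also underlie the examples of B.~Fayad \cite{fayad}. The second is the use of Bernstein's inequality, by Yu.~Ilyashenko \cite{ilyashenko} and R.~P\'erez-Marco \cite{PM}, to pass from convergence for many parameters to uniform convergence. We add auxiliary parameters which separate the resonances from one another. This is what allows us to work in finite-dimensional families.

The same device applies to Birkhoff normal forms. P\'erez-Marco \cite{PM} proved that, for a given non-resonant quadratic part, they are always convergent or generically divergent. Divergence was then obtained by Gong \cite{gong12} for Liouville frequencies, by R.~Krikorian \cite{krikorian} for elliptic fixed points of symplectic maps, and by Fayad \cite{fayad} for arbitrary non-resonant elliptic equilibria. These works are set in infinite-dimensional spaces of functions. In the last section we prove divergence for almost every {\it polynomial} Hamiltonian of any degree at least $3$, whatever the type of the equilibrium, outside the classical cases of convergence (Theorem \ref{ham}).

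\section{Reversible diffeomorphisms of $(\C^{2p},0)$ and their normalization on an ideal}\label{sec2}

In this section we describe all the normal forms of a product of two involutions. We then prove a convergence theorem modulo a monomial ideal.

We write $x=(\xi,\eta)\in\C^p\times\C^p$ and $\zeta_j=\xi_j\eta_j$. Products and exponentials of vectors are taken componentwise, $k\cdot v=\sum k_jv_j$, and $(\mathbf e_j)$ is the standard basis of $\Z^p$. We fix $\lambda\in(\C^*)^p$ such that $\mu=\lambda^2$ is non-resonant, and we set
\begin{equation}\label{linear}
T_1x=(\lambda\eta,\lambda^{-1}\xi),\qquad T_2x=(\lambda^{-1}\eta,\lambda\xi),\qquad Sx=T_1T_2x=(\mu\xi,\mu^{-1}\eta).
\end{equation}
Let $\tau_1,\tau_2$ be germs of holomorphic involutions with linear parts $T_1,T_2$, and let $\sigma=\tau_1\tau_2$.

For a $\C^p$-valued formal series $g(x)$ with $g(0)=0$, let $E_g(x)=(e^{g}\xi,e^{-g}\eta)$. This map preserves $\zeta$, and
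\begin{equation}\label{rules}
E_g\circ E_h=E_{h+g\circ E_h},\qquad T_iE_gT_i=E_{-g\circ T_i}.
\end{equation}
For a series $G$ and $n\in\Z^p$, let $[G]_n$ be the sum of its terms $\xi^A\eta^B$ with $A-B=n$. If $\omega$ depends only on $\zeta$, then
\begin{equation}\label{mode}
[G]_n\circ(E_\omega S)=\mu^ne^{n\cdot\omega}[G]_n .
\end{equation}
The {\bf resonant terms} of a map are the part $[\,\cdot\,]_{\mathbf e_j}$ of its $\xi_j$-component and the part $[\,\cdot\,]_{-\mathbf e_j}$ of its $\eta_j$-component. A map commutes with $S$ if and only if all its terms are resonant, that is, if and only if it has the form $(A(\zeta)\xi,B(\zeta)\eta)$.

\begin{definition}
A {\bf normal form} of $\sigma$ is a formal map which is formally conjugate to $\sigma$ and commutes with its own linear part. We always take this linear part to be $S$, since a linear change of coordinates does not affect convergence.
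\end{definition}

By the Poincar\'e--Dulac theorem, there is a unique formal map $\Psi=\Id+\psi$, with $\psi=O(2)$ free of resonant terms, such that $\Psi^{-1}\sigma\Psi$ is a normal form. We call $\Psi$ and this normal form {\bf distinguished}.

\begin{lemma}\label{formal}
\begin{enumerate}
\item Every normal form of $\sigma$ can be written $E_\omega S$, with $\omega=\omega(\zeta)$ and $\omega(0)=0$. We call $\omega$ a {\bf frequency map} of $\sigma$.
\item If $\omega$ is one frequency map, the others are exactly the series $\omega\circ\chi$, where $\chi_j(\zeta)=\zeta_ju_j(\zeta)$ and $u_j(0)\neq0$ for all $j$.
\item Every transformation $\Psi'$ of $\sigma$ into a normal form equals $\Psi\circ H$, where $H$ is the sum of the resonant terms of $\Psi'$. In particular, $\Psi$ converges if $\Psi'$ does.
\end{enumerate}
\end{lemma}

\begin{proof}
In each group of finite jets, $S$ is the semisimple factor in the Jordan decomposition of a normal form. This factor is unique. Hence a conjugacy between two normal forms commutes with $S$, and a conjugacy between a normal form and its inverse conjugates $S$ to $S^{-1}$.

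Let $\hat\sigma$ be a normal form, and let $\hat\tau_i$ be the involutions in the same coordinates. They conjugate $\hat\sigma$ to its inverse, so $\hat\tau_i=(A(\zeta)\eta,B(\zeta)\xi)$. The induced map $\zeta\mapsto A(\zeta)B(\zeta)\zeta$ is a formal involution with diagonal linear part $A(0)B(0)$. Since $\hat\tau_i^2=\Id$, this linear part is the identity, and so the induced map is the identity. Therefore $\hat\sigma$ preserves $\zeta$, which gives the first point.

If $H=(A(\zeta)\xi,B(\zeta)\eta)$ is invertible, then $H^{-1}E_\omega SH=E_{\omega\circ\chi}S$ with $\chi=AB\zeta$. This gives the second point. Finally, $H=\Psi^{-1}\Psi'$ commutes with $S$, so $[G\circ H]_n=[G]_n\circ H$ for every $G$. Thus $\psi\circ H$ has no resonant term, and $\Psi'=H+\psi\circ H$ gives the third point.
\end{proof}

\begin{definition}
We say that $\sigma$ has the {\bf twist property} if $D\omega(0)$ is invertible. This does not depend on the frequency map, and it is a condition on the $3$-jet of $\sigma$.
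\end{definition}

\begin{theorem}\label{ideal}
Let $p=2$ and $|\mu_1|\neq1$, and let $\mathcal I$ be the monomial ideal $(\xi_2,\eta_2)^2$. Then the distinguished transformation converges modulo $\mathcal I$. Moreover, the distinguished frequency map $\omega$ is such that $\omega(\zeta_1,0)$ converges.
\end{theorem}

\begin{proof}
We may assume $|\mu_1|>1$. Write $(x_1,\dots,x_4)=(\xi_1,\xi_2,\eta_1,\eta_2)$, $(n^1,\dots,n^4)=(\mathbf e_1,\mathbf e_2,-\mathbf e_1,-\mathbf e_2)$ and $\sigma=S+F$. By (\ref{mode}), the equation $\Psi\circ E_\omega S=\sigma\circ\Psi$ gives
\begin{align}
(\mu^ne^{n\cdot\omega}-\mu^{n^i})[\psi_i]_n&=[F_i\circ\Psi]_n, &&n\neq n^i,\ 1\leq i\leq4,\label{c1}\\
\mu_j(e^{\omega_j}-1)\xi_j&=[F_j\circ\Psi]_{\mathbf e_j}, &&j=1,2.\label{c2}
\end{align}
We read these equations modulo $\mathcal I$. Only the indices $n$ with $|n_2|\leq1$ remain. Since $\zeta_2\in\mathcal I$, we can replace $e^{\omega_j}-1$ by $\vartheta_j=e^{\omega_j(\zeta_1,0)}-1$.

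For $|n_2|\leq1$ and $n\neq n^i$, consider the function of two variables
$$
R_{n,i}(y_1,y_2)=\big(\mu^n(1+y_1)^{n_1}(1+y_2)^{n_2}-\mu^{n^i}\big)^{-1}.
$$
Choose $0<\delta<1$ with $|\mu_1|(1-\delta)>1$. On the bidisc $|y_1|,|y_2|\leq\delta$, the first term in the parenthesis tends uniformly to $\infty$ as $n_1\to+\infty$, and to $0$ as $n_1\to-\infty$. The finitely many remaining functions $R_{n,i}$ are holomorphic at the origin, by non-resonance. After decreasing $\delta$, all the $R_{n,i}$ are therefore bounded on the bidisc by one constant $K$. We also take $K\geq|\mu_j|^{-1}$ for $j=1,2$. Let $\prec$ denote domination of Taylor coefficients. Cauchy's inequalities give
$$
R_{n,i}\prec\frac K{1-(y_1+y_2)/\delta}.
$$

For a series $G=\sum G_Qx^Q$, let $G^\sharp(y)=\sum_{x^Q\notin\mathcal I}|G_Q|\,y^{|Q|}$. A monomial outside $\mathcal I$ has no factor in $\mathcal I$, so $(GG')^\sharp\prec G^\sharp G'^\sharp$. Set
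$$
U=y^{-1}\sum_i\psi_i^\sharp,\qquad V=\vartheta_1^\sharp+\vartheta_2^\sharp .
$$
Both series vanish at $0$. Since $F=O(2)$ converges, there is $c>0$ such that
$$
\sum_i(F_i\circ\Psi)^\sharp\prec y\,\Phi(y,U),\qquad\Phi(y,U)=\frac{cy(4+U)^2}{1-cy(4+U)}.
$$
Summing (\ref{c1}) over $n$ and $i$, we get $U\prec K\Phi(y,U)/(1-V/\delta)$. The monomials $\zeta_1^l\xi_j$ lie outside $\mathcal I$, so (\ref{c2}) gives $V\prec K\Phi(y,U)$. Hence $W=U+V$ satisfies
$$
W\prec\frac{2K\,\Phi(y,W)}{1-W/\delta}.
$$
The right-hand side is a series in $(y,W)$ with non-negative coefficients, and it is divisible by $y$. By induction on the degree, $W$ is dominated by the solution of the corresponding equality which vanishes at $0$. This solution converges, by the implicit function theorem.
\end{proof}

\begin{corollary}\label{cor}
Let $p=2$, $|\mu_1|\neq1$ and $|\mu_2|\neq1$. If $\sigma$ has the twist property, then $\tilde\omega(\zeta)=\omega(\zeta_1,0)+\omega(0,\zeta_2)$ is a convergent frequency map of $\sigma$.
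\end{corollary}

\begin{proof}
By Theorem \ref{ideal}, applied to each of the two indices, $\tilde\omega$ converges. It has the same linear part as $\omega$ and agrees with $\omega$ on both axes. So $\chi=\omega^{-1}\circ\tilde\omega$ is a formal diffeomorphism equal to the identity on both axes. Hence $\chi_j$ is the product of $\zeta_j$ by a unit, and Lemma \ref{formal} applies.
\end{proof}

\section{Families of pairs of involutions}\label{sec3}

From now on $p\geq2$. For germs $f,f'=O(2)$, let $\phi=\Id+f$ and $\phi'=\Id+f'$, and set
$$
\sigma_{f,f'}=(\phi^{-1}T_1\phi)(\phi'^{-1}T_2\phi').
$$
No reality condition is imposed in this section. We may permute the indices, and exchange $\xi_j$ with $\eta_j$, which inverts $\lambda_j$. We are then in one of the following cases:
\begin{itemize}
\item[(I)] $|\mu_1|=1$, or else $p\geq3$ and $|\mu_1|>1>|\mu_2|$;
\item[(II)] $p=2$ and $|\mu_1|>1>|\mu_2|$.
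\end{itemize}

\subsection{A hypersurface in the space of frequencies}

Let $\ell(y)=4\log\frac{8+y}{8-y}=y+O(y^3)$. This function is odd, and $e^{\ell/4}$ is rational. We choose a reference frequency map $\omega^0$ as follows.

In case (I), let $\omega^0_j=\ell(\zeta_j)$. In case (II), let $(a,b)$ be one of the two bases
\begin{equation}\label{bases}
a=(1,0),\ b=(0,1)\qquad\text{or}\qquad a=(i,i),\ b=(1,-1)
\end{equation}
of $\C^2$. With $s=\zeta_1+\zeta_2$ and $d=\zeta_1-\zeta_2$, let $\omega^0_j=\ell(a_js)+\ell(b_jd^2)$. Then
$$
\omega^0=\theta(s)\,a+\ell(d^2)\,b,\qquad\theta(s)=\ell(a_1s)/a_1=s+O(s^3).
$$
In both cases we put $\phi_0=E_{-\omega^0/4}$. By (\ref{rules}), the choice $(\phi,\phi')=(\phi_0,\phi_0^{-1})$ gives the map $\sigma_0=E_{\omega^0}S$.

In case (I), every pair $(f,f')$ is called {\bf allowed}. In case (II), a pair is {\bf allowed} if $\phi$ and $\phi'$ have the same $5$-jets as $\phi_0$ and $\phi_0^{-1}$.

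We give the {\bf weight} $n-1$ to the Taylor coefficients of order $n$ of $f$ and $f'$. The Taylor coefficients of the distinguished transformation and of the distinguished frequency map $\omega$ of $\sigma_{f,f'}$ are polynomials in those of $f$ and $f'$. Conjugating by homotheties, we see that they are homogeneous: a coefficient of order $n$ of $\Psi$ has weight $n-1$, and the coefficient of $\zeta^m$ in $\omega$ has weight $2|m|$.

We now write $\omega=(\alpha,\beta)\in\C^{p-1}\times\C$ and choose a smooth formal hypersurface $Y$ in the space of the variables $\zeta$.

In case (I), let $\alpha=(\omega_1,\dots,\omega_{p-1})$, $\beta=\omega_p$ and $Y=\{\zeta_p=0\}$. Let $\Delta$ be the determinant of the linear part of $\alpha|_Y$.

In case (II), write $\omega=\alpha a+\beta b$. For an allowed pair we have $\alpha=s+O(3)$ and $\beta=d^2+O(3)$. The Jacobian determinant of $(\alpha,\beta)$ with respect to $(s,d)$ is $2d+O(2)$, and we let $Y$ be its zero set. We put $\Delta=1$.

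When $\Delta\neq0$, the map $\alpha$ is a coordinate system on $Y$. We then define a formal series $\Gamma=\sum_{m\neq0}\Gamma_m\alpha^m$ by
$$
\beta=\Gamma(\alpha)\quad\text{on }Y.
$$
Its graph is the hypersurface $\omega(Y)$.

\begin{lemma}\label{inv}
Let $(f,f')$ range over the allowed pairs.
\begin{enumerate}
\item The series $\Gamma$ does not depend on the frequency map used to compute it. It converges if $\sigma_{f,f'}$ has a convergent normal form and $\Delta\neq0$.
\item $\Delta^{2|m|}\Gamma_m$ is a polynomial in the Taylor coefficients of $f$ and $f'$. Its monomials have weight at most $c|m|$, where $c$ depends only on $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Replacing $\omega$ by $\omega\circ\chi$, as in Lemma \ref{formal}, replaces $Y$ by $\chi^{-1}(Y)$. This does not change $\omega(Y)$. Suppose that $\omega\circ\chi$ converges. Then $\chi^{-1}(Y)$ is a smooth analytic hypersurface: it is a coordinate hyperplane, or the zero set of a convergent Jacobian determinant with nonzero differential. The convergent map $\alpha\circ\chi$ is a coordinate system on it, so $\Gamma$ converges.

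In case (I), write $\alpha|_Y=L\circ\gamma$, with $L$ linear and $\gamma$ tangent to the identity. The coefficients of $\gamma$ and of $L^{-1}$ have denominator $\Delta$. A coefficient of order $n$ of $\gamma^{-1}$ is a polynomial of degree at most $n-1$ in those of $\gamma$. Since $\Gamma=\beta|_Y\circ\gamma^{-1}\circ L^{-1}$, the product $\Delta^{2|m|}\Gamma_m$ is a polynomial. Homotheties do not change $\Gamma$, and $\Delta$ has weight $2(p-1)$. So this polynomial has weight $4(p-1)|m|$.

In case (II), $\Gamma_m$ is a polynomial in the coefficients of order at least $3$ of $\alpha$ and $\beta$. Replacing $(\alpha,\beta)$ by $(\alpha(r\zeta)/r,\beta(r\zeta)/r^2)$ multiplies $\Gamma_m$ by $r^{m-2}$. Hence each monomial of $\Gamma_m$ is a product of coefficients whose orders $l_i\geq3$ satisfy $\sum(l_i-2)\leq m-2$. Its weight is $2\sum l_i\leq6m$.
\end{proof}

\subsection{A rational family}

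Let $\mathcal K$ be the set of the $k=(k_1,k_2,0,\dots,0)\in\Z^p$ with $k_1\geq5$ and $k_2\geq0$. For $t\in\C^2$, write $t^k=t_1^{k_1}t_2^{k_2}$ and
$$
P=\sum_{k\in\mathcal K}t^k(\xi^k+\lambda^k\eta^k)=B(\xi)+B(\lambda\eta),\qquad B(\xi)=\frac{(t_1\xi_1)^5}{(1-t_1\xi_1)(1-t_2\xi_2)} .
$$
Note that $P\circ T_1=P$. Let $v=(1,\dots,1,2)$. We shall study the family
\begin{equation}\label{family}
\phi=\Theta\circ\phi_0,\qquad\phi'=\phi_0^{-1},\qquad\text{where }\ \Theta=E_{v\,\ell(\eps P)},
\end{equation}
with parameters $(\eps,t)\in\C^3$. The maps $\phi$ and $\phi'$ are rational in $x$, and their degrees are bounded in terms of $p$. Their $5$-jets do not depend on $(\eps,t)$. So the corresponding pairs are allowed, and $\Delta=1$. Expansions in $\eps$ and $t$ are understood coefficient by coefficient.

\begin{lemma}\label{second}
For the family (\ref{family}), the map $\sigma_{f,f'}$ has a frequency map $\omega^0+v\nu$, where $\nu=\eps^2\nu_2+O(\eps^3)$ is a scalar series and
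\begin{equation}\label{nu}
\nu_2=-4\sum_{k\in\mathcal K}t^{2k}\,(k\cdot v)\,\lambda^k\zeta^k\,\frac{\Lambda_k+1}{\Lambda_k-1},\qquad\Lambda_k=\mu^ke^{k\cdot\omega^0(\zeta)}.
\end{equation}
It is obtained by a transformation $E_{v\,u\circ\phi_0}$, where $u=\eps u_1+O(\eps^2)$ and
\begin{equation}\label{u}
u_1=-2\sum_{k\in\mathcal K}t^k\,\frac{\Lambda_k\xi^k-\lambda^k\eta^k}{\Lambda_k-1}.
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{rules}), we have $\phi_0\,\sigma_{f,f'}\,\phi_0^{-1}=(\Theta^{-1}T_1\Theta T_1)\,\sigma_0$. The maps $E_{vh}$ with $h$ scalar form a group. Let $Z=\sum v_j(\xi_j\partial_{\xi_j}-\eta_j\partial_{\eta_j})$, so that $G\circ E_{vh}=G+hZG+O(h^2)$. Modulo $\eps^3$ we have $\Theta^{-1}=E_{v(-\eps P+\eps^2PZP)}$ and $T_1\Theta T_1=E_{-\eps vP}$. Therefore
$$
\Theta^{-1}T_1\Theta T_1=E_{vh},\qquad h=-2\eps P+2\eps^2PZP+O(\eps^3).
$$
Put $\hat\sigma=E_{\omega^0+v\nu}S$ with $\nu=\nu(\zeta)$. The equation $E_{vh}\,\sigma_0\,E_{vu}=E_{vu}\,\hat\sigma$ reads
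$$
u\circ\hat\sigma-u+\nu=h\circ\sigma_0\circ E_{vu}.
$$
By induction on the degree in $x$, it has a unique solution with $[u]_0=0$ and $\nu(0)=0$. The coefficients of this solution are polynomials in $(\eps,t)$ which vanish for $\eps=0$. Since $\phi_0$ commutes with $\hat\sigma$, the map $\phi_0^{-1}E_{vu}\phi_0=E_{v\,u\circ\phi_0}$ transforms $\sigma_{f,f'}$ into $\hat\sigma$.

Write $u=\sum\eps^ju_j$ and $\nu=\sum\eps^j\nu_j$. At order $\eps$ we find
$$
u_1\circ\sigma_0-u_1+\nu_1=-2P\circ\sigma_0=-2\sum t^k(\Lambda_k\xi^k+\Lambda_k^{-1}\lambda^k\eta^k).
$$
This gives $\nu_1=0$ and (\ref{u}). At order $\eps^2$ we find
$$
u_2\circ\sigma_0-u_2+\nu_2=2(PZP)\circ\sigma_0-2u_1\,Z(P\circ\sigma_0).
$$
We apply $[\,\cdot\,]_0$ to this identity. Since $2PZP=Z(P^2)$ and $[ZG]_0=0$ for every $G$, we get $\nu_2=-2[u_1Z(P\circ\sigma_0)]_0$. Now
$$
Z(P\circ\sigma_0)=\sum t^k(k\cdot v)(\Lambda_k\xi^k-\Lambda_k^{-1}\lambda^k\eta^k),
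$$
and only the products $\xi^k\eta^k$ with the same $k$ contribute. This gives (\ref{nu}).
\end{proof}

\begin{proposition}\label{unbounded}
For the family (\ref{family}), there are no constants $\delta,C>0$ such that $|\Gamma_m|\leq C^{|m|}$ for all $m$ and all $|\eps|,|t_1|,|t_2|\leq\delta$. The same holds for the Taylor coefficients of the distinguished transformation.
\end{proposition}

\begin{proof}
We first locate some resonances. Let $\zeta^\circ=a=(1,\dots,1,0)$ and $\theta=\ell$ in case (I), and let $\zeta^\circ=(\frac12,\frac12)$ in case (II). In both cases, the line $\zeta=y\zeta^\circ$ lies in the hypersurface $Y^0$ attached to $\omega^0$, and $\omega^0(y\zeta^\circ)=\theta(y)a$.

Choose a sequence of $k\in\mathcal K$ with $k_1\to\infty$ and $\log|\mu^k|$ bounded. If $|\mu_1|=1$ we take $k_2=0$. Otherwise such a sequence exists because $|\mu_1|>1>|\mu_2|$. In all cases $(\zeta^\circ)^k\neq0$ and $|k\cdot a|\geq k_1$. The principal value of $\log\mu^k$ is bounded, and it is not zero. For large $k_1$ we may thus define
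$$
y_k=\theta^{-1}\big(-\log(\mu^k)/(k\cdot a)\big).
$$
Then
\begin{equation}\label{pole}
y_k\neq0,\qquad y_k\to0,\qquad\Lambda_k(y_k\zeta^\circ)=1 .
\end{equation}

We compute $\Gamma$ from $\omega^0+v\nu$. Let $(\alpha^0,\beta^0)$ and $(v_\alpha,v_\beta)$ be the coordinates of $\omega^0$ and of $v$. In every case $v_\beta\neq0$, and $\beta^0$ vanishes on $Y^0$. In case (I) we have $Y=Y^0$. In case (II) the curve $Y$ has an equation $d=O(\eps^2)$, so $\beta^0=\ell(d^2)$ is $O(\eps^4)$ on it. In both cases we obtain
$$
\Gamma\circ\alpha^0=\eps^2v_\beta\,\nu_2+O(\eps^3)\quad\text{on }Y^0 .
$$

Suppose that $\delta$ and $C$ exist. By Cauchy's inequalities in $(\eps,t)$, every Taylor coefficient of $\Gamma$ with respect to $(\eps,t)$ is a series in $\alpha$ which converges on the polydisc of radius $1/C$. Take the coefficient of $\eps^2t^{2k}$ and restrict it to the line. By (\ref{nu}), the function
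$$
y^{|k|}\,\frac{\Lambda_k(y\zeta^\circ)+1}{\Lambda_k(y\zeta^\circ)-1}
$$
is holomorphic on a disc centred at $0$ and independent of $k$. By (\ref{pole}) it has a pole at $y_k$, which is a contradiction.

We turn to the transformation. The resonant terms of $E_{v\,u\circ\phi_0}$ add up to $\Id+O(\eps^2)$. By Lemma \ref{formal}, this map agrees with $\Psi$ modulo $\eps^2$. By (\ref{u}), the coefficient of $\eps t^k$ in $[\Psi_1]_{k+\mathbf e_1}$ is
$$
-2\,\xi_1\xi^k\,e^{-k\cdot\omega^0/4}\,\Lambda_k/(\Lambda_k-1).
$$
Uniform bounds would make $\Lambda_k/(\Lambda_k-1)$ holomorphic on a polydisc independent of $k$. This again contradicts (\ref{pole}).
\end{proof}

\subsection{From one complex family to almost all real parameters}

The next lemma is a form of the principle used in \cite{ilyashenko,PM}.

\begin{lemma}\label{bernstein}
Let $\mathcal E$ be a real Banach space. Let $(\Pi_m)$ be continuous polynomials on its complexification $\mathcal E_\C$, indexed by nonzero multi-indices, with $\deg\Pi_m\leq c|m|$. Assume that the functions $|\Pi_m|^{1/|m|}$ are not uniformly bounded on some bounded subset of $\mathcal E_\C$. Then the set
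$$
\mathcal X=\{e\in\mathcal E\;:\;\sup_m|\Pi_m(e)|^{1/|m|}<\infty\}
$$
is meagre. If $\mathcal E$ is finite-dimensional, then $\mathcal X$ has Lebesgue measure zero.
\end{lemma}

\begin{proof}
The set $\mathcal X$ is the union of the closed sets $\mathcal X_C=\{|\Pi_m|\leq C^{|m|}\text{ for all }m\}$, where $C$ is a positive integer.

Suppose that some $\mathcal X_C$ contains a ball with centre $e_0$. Let $e_1,e_2$ range over a bounded subset of $\mathcal E$. The polynomial $\Pi_m(e_0+y_1e_1+y_2e_2)$ is bounded by $C^{|m|}$ on a real square $|y_1|,|y_2|\leq r$, with $r$ independent of $m,e_1,e_2$. By Bernstein's inequality, a polynomial of degree $n$ bounded by $1$ on $[-r,r]$ is bounded by $(1+2|y|/r)^n$ at any $y\in\C$. Applying this in each variable, we get
$$
|\Pi_m(e_0+e_1+ie_2)|\leq C^{|m|}(1+2/r)^{2c|m|}.
$$
This contradicts the assumption. Hence each $\mathcal X_C$ is nowhere dense.

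Suppose now that $\dim\mathcal E=n$ and that some $\mathcal X_C$ meets a ball $\mathbb B$ in a set $A$ of positive measure. The Remez inequality of \cite{BG} states that $\sup_{\mathbb B}|\Pi|\leq(4n|\mathbb B|/|A|)^{\deg\Pi}\sup_A|\Pi|$ for every real polynomial $\Pi$. We apply it to the real and imaginary parts of the $\Pi_m$. It shows that $\mathbb B\subset\mathcal X_{C'}$ for some $C'$, which we have just excluded.
\end{proof}

\section{Real analytic manifolds with a maximal complex tangent}

\subsection{Complexification}

We recall the construction of \cite{MW,GS1}. Let $M$ be given by (\ref{M}). Its complexification is parametrized by $(z',w')\in\C^{2p}$, and $M$ corresponds to the fixed set of $\rho(z',w')=(\bar w',\bar z')$. The projection onto the variables $z$ is the branched covering $(z',R_1^2,\dots,R_p^2)$.

The functions $(z',R)$ are coordinates. So this covering has exactly $2^p$ deck transformations, which fix $z'$ and change the signs of some of the $R_j$. Let $\tau_1$ be the one which changes all the signs. We set
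$$
\tau_2=\rho\tau_1\rho,\qquad\sigma=\tau_1\tau_2 ,
$$
and we assume that the eigenvalues $\mu_j^{\pm1}$ of $\sigma$ are non-resonant.

\subsection{Quadrics and their perturbations}

The linear theory below is that of \cite{MW,St,GS1}. We include the short proof.

\begin{lemma}\label{quadric}
There are linear coordinates $(\xi,\eta)$ in which the linear parts of $\tau_1,\tau_2$ are given by (\ref{linear}), and in which $\rho$ is a direct sum of blocks of the following types:
\begin{itemize}
\item {\bf hyperbolic}: $|\lambda_j|=1$ and $\rho(\xi_j,\eta_j)=(\bar\xi_j,\bar\eta_j)$;
\item {\bf elliptic}: $\lambda_j>0$ and $\rho(\xi_j,\eta_j)=(\bar\eta_j,\bar\xi_j)$;
\item {\bf complex}: $\lambda_l=\bar\lambda_j^{-1}$ and $\rho(\xi_j,\eta_j,\xi_l,\eta_l)=(\bar\xi_l,\bar\eta_l,\bar\xi_j,\bar\eta_j)$.
\end{itemize}
Conversely, all such data with $\mu$ non-resonant come from a submanifold (\ref{M}) with $R$ linear.
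\end{lemma}

\begin{proof}
The eigenvalues of $S$ are simple, and $T_iST_i=\rho S\rho=S^{-1}$. So $T_i$ exchanges the eigenlines of $\mu_j$ and $\mu_j^{-1}$, while $\rho$ maps the eigenline of $\mu_j$ to that of $\bar\mu_j^{-1}$. In an eigenbasis, $T_1$ has the form $(c\eta_j,c^{-1}\xi_j)$ on the $j$th plane.

If $|\mu_j|=1$, we scale the coordinates so that $\rho$ has the hyperbolic form. Then $\mu_j=c/\bar c$, and a real scaling gives $|c|=1$. If $\mu_j$ is real, we scale them so that $\rho$ has the elliptic form. Then $\mu_j=|c|^2$, and a rotation gives $c>0$. Otherwise we scale them so that $c^2=\mu_j$, and we carry them to the other plane by $\rho$.

Conversely, each block satisfies $\rho T_1\rho=T_2$. Put $z_j=\xi_j+\lambda_j\eta_j$, $R_j=\xi_j-\lambda_j\eta_j$ and $w_j=\overline{z_j\circ\rho}$. The $z_j$ are invariant under $T_1$, and the $w_j$ under $T_2$. Since $1$ is not an eigenvalue of $S$, the forms $(z',w')$ are coordinates. So are the forms $(z',R)$, and $R\circ T_1=-R$. Thus $R$ defines the required quadric.
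\end{proof}

Let us fix a non-resonant quadric $z_{p+j}=L_j(z',\bar z')^2$, with $L$ linear, and coordinates $x=(\xi,\eta)$ as in the lemma. For a germ $f=O(2)$ and $\phi=\Id+f$, we define
$$
M_f=\big\{\big(z'(\phi(x)),\,L(\phi(x))^2\big)\;:\;\rho x=x\big\}.
$$
In the coordinates $z'\circ\phi$ and $\overline{z'\circ\phi\circ\rho}$, this submanifold has the form (\ref{M}) with $R=L\circ\phi$. Hence $\tau_1=\phi^{-1}T_1\phi$, and the map attached to $M_f$ is $\sigma_{f,\rho f\rho}$. Every submanifold (\ref{M}) for which $R$ has linear part $L$ is an $M_f$: it suffices to solve $z'\circ\phi=z'$ and $L\circ\phi=R$. If $f$ is rational, then $M_f$ is the image of a real vector space by a rational map. It is then {\bf real algebraic}, in the sense that it lies in a real algebraic set of the same dimension.

We shall use two spaces of parameters. The first is the Banach space $\mathcal B$ of the maps $f=\sum_{|Q|\geq2}f_Qx^Q$ with $\sum|f_Q|<\infty$. Every germ belongs to it after a dilation. The second is the finite-dimensional space $\mathcal R_N$ of the pairs $(G,D)$, where $G=O(2)$ is a polynomial map and $D=O(1)$ is a polynomial, both of degree at most $N$. Such a pair defines $f=G/(1+D)$. In both spaces, a Taylor coefficient of order $n$ of $f$ is a polynomial of degree at most $n-1$ in the parameter.

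The operation $f\mapsto\rho f\rho$ comes from a continuous antilinear involution of the parameter space. So the pairs $(f,\rho f\rho)$ form a real Banach space, whose complexification is the space of all pairs $(f,f')$. A polynomial of weight $n$ has degree at most $n$ on it.

For small $\delta$, the family (\ref{family}) with $|\eps|,|t_1|,|t_2|\leq\delta$ is a bounded subset of this complexification. For $\mathcal B$, this is because its members are holomorphic and uniformly bounded on a polydisc of radius greater than $1$. For $\mathcal R_N$, it holds as soon as $N\geq N_0(p)$: after clearing denominators, the coefficients of $G$ and $D$ are polynomials in $(\eps,t)$.

\subsection{The generic behaviour}

\begin{theorem}\label{convergent}
Let $p=2$, and assume that no eigenvalue has modulus one.
\begin{enumerate}
\item For every submanifold (\ref{M}) whose map $\sigma$ has the twist property, $\sigma$ has a convergent normal form.
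\item For $f$ outside a meagre subset of $\mathcal B$, the map $\sigma$ of $M_f$ has the twist property, and every transformation of $\sigma$ into a normal form diverges.
\end{enumerate}
\end{theorem}

\begin{proof}
The first point is Corollary \ref{cor}. The determinant of $D\omega(0)$ is a polynomial in $(f,f')$. It does not vanish for $\phi=E_{-\zeta/4}$ and $\phi'=E_{\zeta/4}$. Hence its real zeros form a nowhere dense set.

By Proposition \ref{unbounded}, we can apply Lemma \ref{bernstein} to the Taylor coefficients of the distinguished transformation. So this transformation diverges outside a meagre set. By Lemma \ref{formal}, all the others then diverge as well.
\end{proof}

\begin{theorem}\label{generic}
Assume that $p\geq3$, or that $p=2$ and some eigenvalue has modulus one. Then all the normal forms of the map $\sigma$ of $M_f$ diverge for $f$ outside a meagre subset of $\mathcal B$. The same holds for almost every element of $\mathcal R_N$, if $N\geq N_0(p)$.
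\end{theorem}

\begin{proof}
We are in case (I). By Lemma \ref{inv}, the polynomials $\Pi_m=\Delta^{2|m|}\Gamma_m$ have degree at most $c|m|$ on the space of parameters. On the family (\ref{family}) we have $\Delta=1$. So Proposition \ref{unbounded} shows that they satisfy the assumption of Lemma \ref{bernstein}.

By Lemma \ref{inv} again, the parameters for which $\sigma$ has a convergent normal form lie in $\mathcal X\cup\{\Delta=0\}$. Since $\Delta$ is a nonzero polynomial, this set is meagre, and it has measure zero in the finite-dimensional case.
\end{proof}

\subsection{Divergence for prescribed eigenvalues}

We can now answer the question of \cite[Problem 11.2]{GS3}.

\begin{theorem}\label{main}
Let $p\geq2$, and let $\mu\in(\C^*)^p$ be non-resonant. The following are equivalent.
\begin{enumerate}
\item The set $\{\mu_1^{\pm1},\dots,\mu_p^{\pm1}\}$ is stable under complex conjugation and contains no negative number.
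\item This set is the spectrum of the map $\sigma$ of some submanifold (\ref{M}).
\item This set is the spectrum of the map $\sigma$ of a real algebraic submanifold (\ref{M}), and all the Poincar\'e--Dulac normal forms of this map diverge.
\end{enumerate}
\end{theorem}

\begin{proof}
The first two conditions are equivalent by Lemma \ref{quadric}, and the third implies the second. Assume the first. In view of Theorem \ref{generic}, it remains to treat case (II). There are two possibilities for the quadric.

If both blocks are elliptic, we arrange that $\mu_1>1>\mu_2>0$ and we use the first basis of (\ref{bases}). For $g=g(\zeta)$ we have $\rho E_g\rho=E_{-\bar g}$, where $\bar g$ is the series with conjugate coefficients. Here $\omega^0$ has real coefficients.

If there is one complex block, we arrange that $|\mu_1|>1$ and we use the second basis. Now $\rho E_g\rho=E_{g^*}$, with $g^*(\zeta_1,\zeta_2)=(\bar g_2,\bar g_1)(\zeta_2,\zeta_1)$. Here $\omega^0=(\ell(is)+\ell(d^2),\,\ell(is)-\ell(d^2))$, so $(\omega^0)^*=-\omega^0$.

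In both cases $\rho\phi_0\rho=\phi_0^{-1}$. Let $f_0$ be the $5$-jet of $\phi_0-\Id$. We consider the rational maps
$$
f=f_0+\frac G{1+D},\qquad(G,D)\in\mathcal R_N,\quad G=O(6).
$$
The pairs $(f,\rho f\rho)$ are allowed. The complexification of this space of parameters describes the pairs $(f_0+G/(1+D),\ \rho f_0\rho+G'/(1+D'))$, which are allowed too. For $N$ large, the family (\ref{family}) with bounded parameters is a bounded subset of it.

By Lemma \ref{inv} and Proposition \ref{unbounded}, we can apply Lemma \ref{bernstein} to the polynomials $\Gamma_m$. So $\Gamma$ diverges for almost every $(G,D)$. By Lemma \ref{inv}, the map $\sigma$ of the corresponding real algebraic submanifold $M_f$ has no convergent normal form.
\end{proof}

\begin{remark}
In case (II), these examples fail to have the twist property, as they must by Theorem \ref{convergent}. Their frequency map has a fold, and the divergent invariant is its curve of critical values. In all cases the proof gives almost every parameter of a family; it does not single out a particular one.
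\end{remark}

\section{Birkhoff normal forms of polynomial Hamiltonians}

In this section, $H_2$ is a real quadratic Hamiltonian on $\R^{2d}$ whose eigenvalues $\pm\lambda_1,\dots,\pm\lambda_d$ are such that the $\lambda_j$ are linearly independent over $\Q$. In complex symplectic coordinates, $H_2=\sum\lambda_j\zeta_j$ with $\zeta_j=\xi_j\eta_j$. For $h=O(3)$, the {\bf Birkhoff normal form} of $H_2+h$ is the unique formal series in $\zeta$ obtained from it by a formal symplectic map tangent to the identity.

If the $\lambda_j$ are independent over $\R$, then $d=1$, or $d=2$ and $\lambda_1/\lambda_2\notin\R$. In these cases the normal form of an analytic Hamiltonian always converges \cite{moser58,giorgilli}. We treat all the other cases.

\begin{theorem}\label{ham}
Assume that the $\lambda_j$ are linearly dependent over $\R$, and let $N\geq3$. Then, for almost every real polynomial $h=O(3)$ of degree at most $N$, the Birkhoff normal form of $H_2+h$ diverges.
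\end{theorem}

For $k\in\Z^d$, let $X_k=\prod_{k_j>0}\xi_j^{k_j}\prod_{k_j<0}\eta_j^{-k_j}$ and $D_k=k\cdot\partial_\zeta$. We use the bracket with $\{\xi_j,\eta_j\}=1$, so that $\{X_k,g(\zeta)\}=X_kD_kg$. We first recall the classical second-order formula.

\begin{lemma}\label{birk}
Let $H_0=\lambda\cdot\zeta+O(\zeta^2)$ be a series in $\zeta$, and let $P=\sum_kP_k(\zeta)X_k$ be $O(3)$. The coefficient of $\eps^2$ in the Birkhoff normal form of $H_0+\eps P$ is
$$
-\frac12\sum_{k\neq0}D_k\Big(\frac{P_kP_{-k}X_kX_{-k}}{D_kH_0}\Big).
$$
\end{lemma}

\begin{proof}
Let $\chi=\sum_{k\neq0}P_kX_k/D_kH_0$, so that $\{H_0,\chi\}=P_0-P$. The time-$\eps$ flow of $\chi$ transforms the Hamiltonian into
$$
H_0+\eps P_0+\tfrac12\eps^2\{P+P_0,\chi\}+O(\eps^3).
$$
The rest of the normalization is $\Id+O(\eps^2)$, and it does not change the part $[\,\cdot\,]_0$ modulo $\eps^3$. We conclude with the identity $\{gX_k,g'X_{-k}\}=D_k(gg'X_kX_{-k})$, valid for functions $g,g'$ of $\zeta$.
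\end{proof}

Next we consider, in one degree of freedom, the Hamiltonian $K=\xi\eta+q^3$ with $q=\xi+\eta$. There is a convergent symplectic map $\Phi$, tangent to the identity, such that $K\circ\Phi=\kappa(\zeta)$. We write $q\circ\Phi=\sum_{n\in\Z}c_n(\zeta)X_n$.

\begin{lemma}\label{cubic}
We have $\kappa=\zeta-30\zeta^2+O(\zeta^3)$ and $c_n(0)=|n|$. There is $r>0$ such that $c_n(\zeta)\neq0$ for all $n\neq0$ and all $|\zeta|<r$.
\end{lemma}

\begin{proof}
The expansion of $\kappa$ follows from Lemma \ref{birk}. Along the flow of $K$ we have $\ddot q=q+6q^2$ and $\dot q^2=4q^3+q^2-4K$. In the normalizing coordinates, the flow is $(e^{\kappa'\tau}\xi,e^{-\kappa'\tau}\eta)$. On the axis $\eta=0$, the first equation becomes $(\xi\partial_\xi)^2q=q+6q^2$. Its only solution of the form $\xi+O(\xi^2)$ is $\xi/(1-\xi)^2$. The other axis is similar, so $c_n(0)=|n|$.

For small $\zeta\neq0$, the cubic $4q^3+q^2-4\kappa(\zeta)$ has simple roots. So, on an orbit with $|\xi|=|\eta|$, the function $q+\frac1{12}$ is a translate of a Weierstrass function $\wp(\tau)$. It has no pole on the line $\kappa'\tau\in i\R$. It has the period $2\pi i/\kappa'$, which is primitive because $c_1(\zeta)\neq0$. On such a line, the classical Fourier expansion of $\wp$ is
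$$
\text{const}+\kappa'^2\sum_{n\geq1}\frac n{1-Q^n}\,(w^n+Q^nw^{-n}),
$$
where $w$ is a constant multiple of $e^{\pm\kappa'\tau}$ and $0<|Q|<|w|<1$. None of its nonconstant terms vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ham}]
Choose a real relation $\sum_{j\in J}r_j\lambda_j=0$ with minimal support. We may assume that $J=\{1,2\}$ or $J=\{1,2,3\}$. Put $J'=J\setminus\{1\}$ and $q_j=\xi_j+\eta_j$. Let $P=q_1q_2^2$ in the first case and $P=q_1q_2q_3$ in the second, and let $d_j$ be the degree of $P$ in $q_j$. We consider the complex cubic family
$$
H=H_2+\lambda_1q_1^3+\sum_{j\in J'}\lambda_jt_jq_j^3+\eps P .
$$
The coefficient of $\zeta^m$ in the Birkhoff normal form is a polynomial in $h$ of degree at most $2|m|$, by homogeneity. Suppose that the theorem is false. By Lemma \ref{bernstein}, these coefficients are bounded by $C^{|m|}$ for $(\eps,t)$ in the unit polydisc. Hence all the Taylor coefficients of the normal form with respect to $(\eps,t)$ converge on one polydisc in $\zeta$.

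We apply $\Phi$ in the first pair of variables, and $t_j^{-1}\Phi(t_j\,\cdot)$ in the $j$th pair for $j\in J'$. Then $H$ becomes $H_0+\eps\sum P_kX_k$, where $k$ is supported in $J$ and
\begin{align*}
H_0&=\lambda_1\kappa(\zeta_1)+\sum_{j\in J'}\lambda_jt_j^{-2}\kappa(t_j^2\zeta_j)+\sum_{j\notin J}\lambda_j\zeta_j,\\
P_k&=c_{k_1}(\zeta_1)\prod_{j\in J'}t_j^{|k_j|-d_j}\,c^{(j)}_{k_j}(t_j^2\zeta_j).
\end{align*}
Here $c^{(j)}_n$ is the coefficient of $X_n$ in $(q\circ\Phi)^{d_j}$. By Lemma \ref{cubic}, $c^{(j)}_n(0)>0$ for $|n|\geq2$.

Choose a sequence of primitive integer vectors $k$, supported in $J$, whose directions tend to that of $(r_j)$. This direction is irrational, so $|k_j|\to\infty$ for all $j\in J$. Let $F_k(\zeta)$ be the coefficient of $\eps^2\prod_{j\in J'}t_j^{2(|k_j|-d_j)}$ in the normal form. By Lemma \ref{birk}, $F_k$ is a sum over the $n\neq0$ supported in $J$ with $|n_j|\leq|k_j|$ for $j\in J'$. The denominator of the $n$th term is a power, bounded in terms of $k$, of
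$$
\Omega_n(\zeta_1)=n_1\lambda_1\kappa'(\zeta_1)+\sum_{j\in J'}n_j\lambda_j .
$$

We decrease $r$, independently of $k$, so that on the disc $|\zeta_1|<r$ the function $\kappa'$ is injective, $|\kappa'|>1/2$, and the functions $c_lc_{-l}\,\zeta_1^{|l|}$ and their derivatives decay geometrically in $|l|$. For fixed $k$ and large $|n_1|$, we have $|\Omega_n|\geq|n_1\lambda_1|/4$ on this disc. So the sum defines a meromorphic function on $\{|\zeta_1|<r\}\times\C^{d-1}$. It is holomorphic at the origin, with Taylor series $F_k$.

The ratio $-\sum_{j\in J'}k_j\lambda_j/(k_1\lambda_1)$ tends to $1$ and is different from $1$. Hence, for large $k$, the function $\Omega_k$ has a simple zero $y_k\neq0$, and $y_k\to0$. If $\Omega_n(y_k)=0$, then $n$ is proportional to $k$, because the $\lambda_j$ are independent over $\Q$. Since $k$ is primitive and $|n_2|\leq|k_2|$, this forces $n=\pm k$. These two terms add up to a nonzero multiple of
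$$
D_k\big(c_{k_1}(\zeta_1)\,c_{-k_1}(\zeta_1)\,X_kX_{-k}/\Omega_k(\zeta_1)\big).
$$
By Lemma \ref{cubic}, this function has a double pole along $\zeta_1=y_k$. So the series $F_k$ cannot all converge on one polydisc, which is a contradiction.
\end{proof}

\begin{remark}
For $d=2$, the proof only uses the cubic terms $q_1^3$, $q_2^3$ and $q_1q_2^2$. So it also applies to the H\'enon--Heiles type family
$$
\tfrac12(p_1^2+p_2^2+w_1^2x_1^2+w_2^2x_2^2)+A_1x_1^3+A_2x_2^3+A_3x_1x_2^2 .
$$
If $w_1/w_2$ is irrational, its Birkhoff normal form diverges for almost every $(A_1,A_2,A_3)\in\R^3$.
\end{remark}

\end{document}
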